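# Integer programming in single-exponential time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized algorithm for mixed-integer linear programming with $n$ integer variables that runs in time $2^{O(n)}$ times a polynomial in the input length. The previous bound was $(\log n)^{O(n)}$. The proof rests on a covering theorem with no dimension-dependent loss. That theorem also shows that the flatness constant is $O(n)$ and the subspace flatness constant is $O(\log n)$, both optimal. As an application, Max-Min Fair Matching with arbitrary size constraints is solvable in time $2^{O(k)}\mathrm{poly}$.

## 1. Introduction

Boehmer and Koana [BK] solve Max-Min Fair Matching with $k$ right-hand vertices in time $O^*(k^{O(k)})$, and in time $O^*(2^{2^{O(k)}})$ if all $k$ vertices must be used. They ask whether arbitrary size constraints can be handled, and whether time $O^*(2^k)$ is possible. Like many parameterized algorithms, theirs calls integer programming, for which no single-exponential algorithm was known.

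**Previous results.** Lenstra [Le] showed that integer programming is fixed-parameter tractable in the number $n$ of variables, and Kannan [Ka] obtained $n^{O(n)}$. The best bound is $(\log n)^{O(n)}$, due to Reis and Rothvoss [RR], who build on Dadush's subspace branching. Exact single-exponential algorithms are known for the closest vector problem in $\ell_2$ [MV] and in some other $\ell_p$ norms [AM, KKL].

The best geometric bounds are due to Letwin, Reis and Rothvoss [LRR]: $O(n\sqrt{\log n})$ for the flatness constant and $O(\log^{3/2}n)$ for the subspace flatness constant. The latter constant is $\Omega(\log n)$ [KL], so improving it cannot by itself give time $2^{O(n)}$.

**Theorem 1.** There is a randomized algorithm that, given a rational system $Ax+By\le b$ of encoding length $L$, finds a solution with $x\in\mathbb Z^n$ and $y$ real, or reports that none exists. It runs in time $2^{O(n)}L^{O(1)}$ and is correct with probability at least $2/3$.

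This includes exact closest vector in $\ell_1$ and $\ell_\infty$.

For a rational subspace $U\subseteq\mathbb R^n$, we also write $U$ for a matrix whose rows form a basis of $U\cap\mathbb Z^n$. For positive definite $\Sigma$ put
$$\varphi_\Sigma(U)=\tfrac12\log\det(U\Sigma U^{T}),\qquad \varphi_\Sigma(0)=0.$$
This function of $U$ is submodular. A set $P$ *covers* a rational subspace $E$ if some translate $P'$ of $P$ satisfies $(P'\cap E)+(\mathbb Z^n\cap E)=E$. The symbols $C,C_1,C_2,\dots$ denote universal constants.

**Theorem 2.** Let $X_1,\dots,X_N$ have log-concave densities supported in convex bodies $K_i\subset\mathbb R^n$, with covariances $\Sigma_i$. There is a rational subspace $U$ such that $\frac1N\sum K_i$ covers $U^\perp$ and $\frac1N\sum\varphi_{\Sigma_i}(U)\le C\dim U$.

**Corollary 3.**

(a) A convex body with no interior integer point has lattice width $O(n)$.

(b) If $K$ is a convex body with $\mathrm{vol}(UK)\ge1$ for all rational $U\ne0$, then $C\log(2n)K$ covers $\mathbb R^n$.

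(c) If every sublattice of $\Lambda^*$ has determinant at least 1, then $\Lambda+[-3\pi,3\pi]^n=\mathbb R^n$.

**Corollary 4.** Max-Min Fair Matching with arbitrary size constraints has a randomized $O^*(2^{O(k)})$-time algorithm.

*Proof.* Take an integer variable $x_v$ for each right vertex $v$. Each left vertex $u$ sends one unit of flow to the nodes $(v,\mathrm{col}(u))$ with $v$ adjacent to $u$. The arc $(v,c)\to v$ has bounds $[x_v,x_v+\ell]$, where $\ell$ is the fairness threshold. The arc from $v$ to the sink carries the size constraints. For integral $x$, a feasible flow can be made integral, and it is then a fair matching. Every fair matching arises in this way. Apply Theorem 1. ∎

Our constants are large, and we do not obtain the base 2 asked for in [BK].

**Inputs from convex geometry.** Let $Y\in\mathbb R^k$ have a log-concave density $g$. The Kannan–Lovász–Simonovits conjecture, proved in the recent preprints [BKL, BaK], states that for isotropic $Y$,
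$$\mathrm{Var}\,f(Y)\le C_P\,\mathbb E|\nabla f(Y)|^2\tag{1}$$
with $C_P$ universal. By the slicing theorem [KLe] and [BM], the differential entropy satisfies
$$\big|h(Y)-\tfrac12\log\det\mathrm{Cov}\,Y\big|\le Ck,\qquad 0\le h(Y)+\log\max g\le k.\tag{2}$$

**Method and credit.** Section 2 produces lattice points from singular divisors on $(\mathbb C^*)^n$. It borrows the cutting of log canonical centers from work on Fujita's conjecture (see [Kaw]). It borrows basis-type divisors and bases adapted to two filtrations from K-stability [FO, AZ]. Ambro and Ito [AI] earlier connected flatness with vanishing theorems. Our Fisher information hypothesis is suggested by the proof of the Komlós conjecture by Guo, Fang and Lu (see [KaL]).

Section 3 deduces Theorem 2, and Section 4 finds the subspaces it promises. Sections 5 and 6 bound the entire branching tree by a single potential.

## 2. Covering from Fisher information

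For a density $f$, let $J(f)=\int\nabla f\,\nabla f^T/f$.

**Theorem 5.** Let $f_1,\dots,f_N$ be Lipschitz probability densities supported in convex bodies $K_i$, with $J(f_i)\preceq\Sigma_i^{-1}$. There is a rational $U$ such that $P=\frac1N\sum K_i$ covers $U^\perp$, and either $U=0$ or
$$\frac1N\sum_i\exp\big(\varphi_{\Sigma_i}(U)/\dim U\big)<3.\tag{3}$$

### 2.1 Tools

Let $T=(\mathbb C^*)^n$, with identity $1$. A *divisor* is a finite sum $D=\sum c_F\,\mathrm{div}F$ over nonzero Laurent polynomials, with rational $c_F\ge0$. Its Newton polytope is $\mathrm{Newt}(D)=\sum c_F\mathrm{Newt}(F)$.

A *valuation* $v$ is the order of vanishing along a prime divisor on a smooth birational model of $T$. Its *center* is the closure of the image of that prime divisor. Its *log discrepancy* $A(v)$ is one plus the order of the Jacobian.

The divisor $D$ is *log canonical (lc)* at $x$ if $v(D)\le A(v)$ whenever the center of $v$ contains $x$. If moreover equality holds for such a $v$, its center is an *lc center*. A log resolution reduces these conditions to finitely many valuations. Hence the lc locus is open and there are finitely many lc centers. Strict inequality for all such $v$ is equivalent to integrability of $\prod|F|^{-2c_F}$ near $x$. See [La, Ch. 9].

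We use four standard theorems.

- **(G1)** On the lc locus, every component of an intersection of lc centers is an lc center [Kaw, Prop. 1.5].
- **(G2)** If the polynomials of $D_b$ depend algebraically on a parameter $b$ and the weights are fixed, then the pairs $(b,x)$ with $D_b$ not lc at $x$ form a Zariski closed set [La, §9.5.D].
- **(G3)** If $D+c\,\mathrm{div}(F+Q)$ is lc at $x$, then so is $D+\lambda\,\mathrm{div}F+(c-\lambda)\,\mathrm{div}Q$ for some real $\lambda\in[0,c]$. This follows from the multiplier ideal formula $\mathcal J((\mathfrak a_1+\mathfrak a_2)^c\mathfrak b^\beta)=\sum_\lambda\mathcal J(\mathfrak a_1^\lambda\mathfrak a_2^{c-\lambda}\mathfrak b^\beta)$ [JM]. Scale all weights by $1-\varepsilon$, note that one summand is trivial at $x$, and let $\varepsilon\to0$.
- **(G4)** On a Stein manifold with Kähler form $\omega$, suppose $i\partial\bar\partial\psi\ge\eta\omega$ with $\eta>0$. Then every $\bar\partial$-closed $(n,1)$-form in $L^2(e^{-\psi})$ is $\bar\partial$ of an $(n,0)$-form in $L^2(e^{-\psi})$ [De, Ch. 5].

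**Lemma 6.** If $\{1\}$ is an lc center of $D$, then $\mathrm{Newt}(D)$ covers $\mathbb R^n$.

*Proof.* Fix $\tau\in\mathbb R^n$ and $\eta>0$. Write $\xi=(\log|z_i|)_i$ and put
$$\psi=(1-\varepsilon)\sum c_F\log|F|^2+\eta\log\sum_i|z_i-1|^2+\eta\sqrt{1+|\xi|^2}-2\langle\tau,\xi\rangle .$$
For small $\varepsilon>0$, the function $e^{-\psi}$ is not integrable at $1$, but it is locally integrable on a punctured neighborhood. Let $\chi$ be a smooth cutoff supported in that neighborhood and equal to 1 near $1$.

Apply (G4) with $\omega=i\partial\bar\partial\sqrt{1+|\xi|^2}$, trivializing $n$-forms by $\bigwedge dz_i/z_i$. We get $u$ with $\bar\partial u=\bar\partial\chi$ and $\int|u|^2e^{-\psi}<\infty$ for Haar measure. Near $1$ the function $u$ is holomorphic, so $u(1)=0$. Thus $\chi-u$ is holomorphic and nonzero.

We have $\psi\le2h_Z(\xi)+O(1)$, where $h_Z$ is the support function of $Z=(1-\varepsilon)\mathrm{Newt}(D)-\tau+2\eta B_2^n$. By Parseval, any monomial $z^m$ in the Laurent series of $\chi-u$ satisfies $\int e^{2\langle m,\xi\rangle-2h_Z(\xi)}d\xi<\infty$. Hence $m\in Z$. Let $\eta,\varepsilon\to0$. ∎

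**Lemma 7 (replacement).** Suppose $v(D)=A(v)$ and $D$ is lc along the center $G$ of $v$. Form $D'$ by replacing each $F$ by some $F'$ with $v(F'-F)>v(F)$. Then $D'$ is lc along $G$, and $D,D'$ have the same lc centers inside $G$.

*Proof.* Let $x\in G$, and let $B$ be a divisor with $D+B$ lc at $x$. Replace one polynomial at a time, applying (G3) to $F=F'+(F-F')$. Evaluating at $v$ forces $\lambda=c_F$. So $D'+B$ is lc at $x$. The converse holds by symmetry.

A proper subvariety $Z$ of the lc locus is an lc center exactly when adding $\eta\,\mathrm{div}Q$ destroys log canonicity at all points of $Z$, for every $\eta>0$ and every $Q\ne0$ vanishing on $Z$. So the centers agree too. ∎

A basis of a finite-dimensional filtered space is *adapted* if it contains a basis of each step of the filtration. For the filtration by a valuation $v$, the adapted bases are those maximizing $\sum v(F)$. Any two filtrations have a common adapted basis.

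### 2.2 Configurations

For finite $S\subset\mathbb Z^n$ let $V_S=\mathrm{span}\{z^m:m\in S\}$. A *configuration* consists of the following data.

- A rational subspace $E$, with its subtorus $G=\{z:z^u=1\text{ for all }u\in\mathbb Z^n\cap E\}$.
- A valuation $v$ pulled back from a valuation on $T/G$ with center $\{1\}$. So $v$ has center $G$, and $v(F)$ is the minimum of $v$ over the $G$-eigencomponents of $F$. If $E=0$ we use the trivial valuation, with $A(v)=0$.
- A finite list of finite sets $S\subset\mathbb Z^n$. Each has a rational weight $c_S>0$ and a rational subspace $E_S\subseteq E$ modulo which its points are distinct.

A *system* is a choice of a basis $\mathcal B_S$ of each $V_S$. Its divisor is $\sum_Sc_S\sum_{F\in\mathcal B_S}\mathrm{div}F$. We require:

- **(C1)** The divisor $D$ of every $v$-adapted system satisfies $v(D)=A(v)$ and is lc along $G$.
- **(C2)** $v(z^u-1)>v(F)$ for all $u\in\mathbb Z^n\cap E_S$ and all nonzero $F\in V_S$.

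The next lemma limits the total weight of a configuration.

**Lemma 8.** Suppose $k=\dim G\ge1$. For each $S$, let $\bar S$ be its image in $\mathbb Z^n/(\mathbb Z^n\cap E_S)$, and let $\pi$ map this group onto $\mathbb Z^n/(\mathbb Z^n\cap E)$. Let $\ell$ be any set-theoretic section of $\pi$. For $p\in\ker\pi$ put $S_p=\{y:p+\ell(y)\in\bar S\}$. Then
$$\sum_Sc_S\sum_p\Big(\frac{|S_p|^{1+1/k}}{2e}-|S_p|\Big)\le1 .$$

*Proof.* Fix a splitting $\mathbb Z^n=(\mathbb Z^n\cap E)\oplus\mathbb Z^k$. For each $S$, split $\mathbb Z^n\cap E$ further as $(\mathbb Z^n\cap E_S)\oplus\ker\pi$, and write $\ell(y)=(\sigma(y),y)$. The map $(u,q,y)\mapsto(0,q-\sigma(y),y)$ is injective on $S$. Call its image $S'$ and the induced isomorphism $F\mapsto F'$.

By (C2), deleting $u$ changes $F$ by an element of larger valuation. So does multiplying the eigencomponents by $z^{-\sigma(y)}$, because $v(z^{-\sigma(y)}-1)>0$. Hence $v(F'-F)>v(F)$. By Lemma 7, (C1) also holds for the sets $S'$.

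The splitting gives $T=(T/G)\times G$. Let $o$ be the order of vanishing along $(T/G)\times\{1\}$. Choose a system for the sets $S'$ adapted to both $v$ and $o$, with divisor $D$. The prime divisors defining $v$ and $o$ meet transversally on a product model. Blowing up their intersection gives a valuation that is at least $v+o$, has center $\{1\}$, and has log discrepancy $A(v)+k$. (If $E=0$, use $o$ itself.) Therefore $o(D)\le k$.

In an $o$-adapted basis of $V_{S_p}$, at most $\binom{a+k}{k}\le(e(a+k)/k)^k$ elements have order at most $a$. So the $i$-th smallest order is at least $k(i^{1/k}/e-1)$, and the orders sum to at least $k(|S_p|^{1+1/k}/(2e)-|S_p|)$. Multiplied by $z^p$, these bases together form a basis of $V_{S'}$. An adapted basis has at least as large a sum. ∎

**Lemma 9.** Take a configuration with $G\ne\{1\}$. Add finitely many new sets $S$, with points distinct modulo $E_S:=E$ and weights $cw_S$, where the $w_S$ are positive rationals. Suppose (C1) fails for large $c$. Then there is a largest $c\ge0$ for which (C1) holds, and it is rational. For this $c$, the enlarged list is a configuration for $(E,v)$, and also for some $(E',v')$ with $E'\supsetneq E$. Sets of weight zero are omitted.

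*Proof.* Every nonzero $F$ in a new $V_S$ has $v(F)=0$. So only the lc requirement can fail.

*Step 1: a smaller center.* Let $c$ be the supremum of the valid multipliers. For rational $c'>c$, consider the pairs (adapted system, point of $G$) at which log canonicity fails. By (G2) they form a nonempty closed set. These sets decrease as $c'\downarrow c$, so by Noetherianity they have a common pair.

For this pair, some valuation on a log resolution attains equality at $c$ and is positive on a new polynomial. Thus $c$ is rational, and some lc center meets $G$ without containing it. By (G1) there is an lc center $Z\subsetneq G$.

*Step 2: making the center a subtorus.* Fix $G$-invariant decompositions $V_S=\bigoplus_\gamma V_{S,\gamma}$ that split the $v$-filtration. Call a system *split* if it consists of bases of these summands. By Lemma 7, we may assume that the system from Step 1 is split.

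Choose a subtorus $H\subseteq G$ of maximal dimension such that some split system of $H$-eigenvectors has an lc center $Z\subsetneq G$. There are finitely many lc centers and $H$ is connected, so $Z$ is $H$-invariant.

Suppose $\dim Z>\dim H$, and write $G=H\times G''$. Then $Z\cap G''$ contains a branch of a curve tending to infinity. The branch has the form $\rho(s)u(s)$ for small $s\ne0$, where $\rho$ is a nontrivial one-parameter subgroup of $G''$ and $u$ is holomorphic with $u(0)\in G''$.

Let $w$ be a valuation witnessing the center $Z$. In each $H$-eigenspace of each $V_{S,\gamma}$, choose a new basis adapted both to $w$ and to the filtration by least $\rho$-weight. This does not decrease $w(D)$, so $Z$ remains an lc center. Also choose $Q\ne0$ vanishing on $Z$, with exponents distinct modulo $E$.

Substitute $z\mapsto\rho(s)z$, divide each polynomial by its lowest power of $s$, and let $s\to0$. The system tends to a split system of eigenvectors for $H\rho(\mathbb C^*)$, with divisor $D_0$. The polynomial $Q$ tends to some $Q_0$ that does not vanish identically on $G$.

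By (G2), $D_0+\eta\,\mathrm{div}Q_0$ is not lc at $u(0)$ for any $\eta>0$. By (C1), $D_0$ is lc there. So an lc center of $D_0$ passes through $u(0)$ and lies in $\{Q_0=0\}$. Intersecting it with $G$ contradicts the maximality of $H$.

Hence $Z$ is a coset of $H$. After translating by an element of $G$, we have $Z=H$. Let $E'$ be the subspace corresponding to $H$.

*Step 3: the new valuation.* Let $(\mathcal B_S)$ be this system and $D$ its divisor. Consider all pairs $(F,Q)$ with $F\in\mathcal B_S$ and either

- $Q\in\mathcal B_S$ with $v(Q)>v(F)$, or
- $Q=z^u-1$ with $u$ in a fixed basis of $\mathbb Z^n\cap E_S$.

Choose an integer $m$ with $(m-1)v(Q)>m\,v(F)$ for all pairs. Divide $F$ and $Q$ by monomials to get $H$-invariant polynomials $\bar F,\bar Q$. Form $D_{F,Q}$ from $D$ by replacing $\mathrm{div}F$ with $\frac1m\mathrm{div}(\bar F^m+\bar Q^{m-1})$.

By Lemma 7, each $D_{F,Q}$ is lc along $G$, and the average of $D$ and all the $D_{F,Q}$ has lc center $H$. This average is pulled back from $T/H$, so the center is witnessed by a valuation $v'$ pulled back from $T/H$. Every term of the average must satisfy $v'(\cdot)=A(v')$. Hence $v'(\bar F^m+\bar Q^{m-1})=m\,v'(F)$, which gives $(m-1)v'(Q)\ge m\,v'(F)$. Also $v'(Q)>0$, since $Q$ vanishes on $G$. So
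$$v'(Q)>v'(F)\quad\text{for every pair.}\tag{4}$$

A system adapted to both $v$ and $v'$ is lc along $G$, so its $v'$-value is at most $A(v')=v'(D)$. Hence $(\mathcal B_S)$ is $v'$-adapted. By (4), the $v'$-filtration of each $V_S$ refines the $v$-filtration. So every $v'$-adapted system is $v$-adapted, which gives (C1) for $v'$. The pairs of the second kind give (C2). ∎

### 2.3 The sets

Fix $f=f_i$, $\Sigma=\Sigma_i$, a rational $U$ of dimension $k\ge1$, and a large integer $t$. Let $\lambda=\Sigma U^T(U\Sigma U^T)^{-1}$, a right inverse of $U$. For $x\in U^\perp$ and $s>0$ put
$$\Omega_U(x,s)=\{y\in\mathbb Z^k:f(x+\lambda y/t)>s\}.$$
Normalize $dx$ so that $\mathbb Z^n\cap U^\perp$ has covolume one. By Riemann sums, $t^{-k}\iint|\Omega_U|\,dx\,ds\to1$.

**Lemma 10.** Let $U'\subseteq U$ have dimension $j\ge1$, and write $U'=\pi U$ with $\pi:\mathbb Z^k\to\mathbb Z^j$. There is a section $\ell$ of $\pi$ for which the slices $\Omega_p=\{y:p+\ell(y)\in\Omega_U(x,s)\}$ satisfy
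$$\liminf_{t\to\infty}\;t^{-k-1}\iint\sum_{p\in\ker\pi}|\Omega_p|^{1+1/j}\,dx\,ds\ \ge\ 2e^{\varphi_\Sigma(U')/j}.$$

*Proof.* Let $\lambda'$ be the right inverse attached to $U'$. Then $\lambda'=\lambda U\lambda'$. Choose $\ell(y)$ within bounded distance of $U\lambda'y$.

The map $(x,q)\mapsto x'=x+\lambda q$ is a measure-preserving bijection from $U^\perp\times(\ker\pi\otimes\mathbb R)$ to $U'^\perp$. If $q$ is in the cell of the lattice $t^{-1}\ker\pi$ at $p/t$, then $\Omega_p\supseteq\Omega_{U'}(x',s+O(1/t))$, because $f$ is Lipschitz. By Fatou's lemma, the left side is at least $\iint m^{1+1/j}\,dx'ds$, where
$$m(x',s)=\mathrm{vol}\{y\in\mathbb R^j:f(x'+\lambda'y)>s\}.$$

Give $\mathbb R^j$ the quadratic form $(U'\Sigma U'^T)^{-1}$. The Fisher information in each unit direction is at most 1, so $\iint|\nabla_yf|\,dx'dy\le\sqrt j$. The Euclidean isoperimetric constant is $j\,\mathrm{vol}(B_2^j)^{1/j}\ge2\sqrt j$. The coarea formula therefore gives
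$$2\sqrt j\;e^{\varphi_\Sigma(U')/j}\iint_{m>0}m^{1-1/j}\le\sqrt j .$$
Since $\iint m=1$, Cauchy–Schwarz finishes the proof. ∎

*Proof of Theorem 5.* Translate so that $0\in\mathrm{int}P$. If $P$ covers $E$, then $\mathbb Z^n\cap E$ is generated by vectors of length at most $\mathrm{diam}P$. So $P$ covers only finitely many subspaces. We take $t$ large enough for all of them.

Define a family of sets for $U$ as follows. For each $i$ and each nonempty set $\Omega$ that occurs as $\Omega_U(x,s)$ with positive measure, choose $S\subset\mathbb Z^n$ within distance $O(1)$ of $tK_i$ such that $U$ maps $S$ bijectively to $\Omega$. Give it a rational weight
$$w_S=(1+o(1))\,N^{-1}t^{-k-1}\,\mathrm{measure}\{(x,s):\Omega_U(x,s)=\Omega\}.$$
Then $\sum w_S|S|=O(1/t)$ and $\sum w_S|S|\,\mathrm{conv}S\subseteq P+o(1)B_2^n$.

Start from the empty configuration with $E=0$. Suppose $P$ covers the current $E$, and put $U=E^\perp$. Stop if $U=0$ or (3) holds. Otherwise add the family for $U$.

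Let $\bar c$ be the sum of the multipliers of all families added so far. Whenever (C1) holds, Lemmas 8 and 10 give $\bar c\,(3/e-o(1))\le1$, so $\bar c<0.95$. Lemma 9 now gives a configuration with $E'\supsetneq E$, all of whose divisors have Newton polytope inside $P$.

Take an adapted system of eigenvectors for the new subtorus $H$, divide its members by monomials, and apply Lemma 6 on $T/H$. It shows that $P$ covers $E'$. The process stops within $n$ rounds. ∎

## 3. Log-concave vectors and flatness

The next proof uses Stein kernels as in [CFP]. A related self-improving argument for Dirichlet eigenvalues appears in [CS].

**Lemma 11.** If $X$ has a log-concave density supported in a convex body $K$, then $K$ supports a smooth density $f$ with $J(f)\preceq C\,\mathrm{Cov}(X)^{-1}$.

*Proof.* Assume $X$ is isotropic, and fix a unit vector $u$. By (1) and Riesz representation, there is a vector field $\xi$ with $\mathbb E|\xi(X)|^2\le C_P$ and $\mathbb E\langle\xi(X),\nabla g(X)\rangle=\mathbb E\langle u,X\rangle g(X)$ for all smooth $g$. Testing linear $g$ gives $\mathbb E\xi(X)=u$.

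Let $Y$ have a smooth density $f$ supported in $K$ with $\|J(f)\|<\infty$. Take independent copies $X_1,\dots,X_m$ of $X$, where $m=\lceil8C_P\rceil$. Then $Z=\frac12Y+\frac1{2m}\sum X_i$ has a smooth density supported in $K$. Put $\zeta=u-\frac1m\sum\xi(X_i)$, so that $\mathbb E|\zeta|^2\le1/8$. Integrating by parts in each variable gives
$$\mathbb E\,\partial_ug(Z)=2\,\mathbb E\Big[g(Z)\Big(\sum_i\langle u,X_i\rangle-\langle\zeta,\nabla\log f(Y)\rangle\Big)\Big].$$
The two terms in the inner bracket are uncorrelated. So the Fisher information of $Z$ in direction $u$ is at most $4m+\|J(f)\|/2$. The law of $Z$ does not depend on $u$. Iterating gives a density with $\|J\|\le9m$. ∎

Theorem 2 follows from Theorem 5, Lemma 11 and Jensen's inequality.

*Proof of Corollary 3.* Apply Theorem 2 to the uniform distribution on $K$, and let $k=\dim U$. If $k\ge1$, let $g$ be the density of $UX$. The Rogers–Shephard section–projection inequality and (2) give
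$$\mathrm{vol}(UK)\le\binom nk\big/\max g\le(Cn/k)^k.\tag{5}$$

(a) After shrinking slightly, $K$ does not cover $\mathbb R^n$, so $k\ge1$. By (5), the difference body inequality and the Bourgain–Milman inequality, the polar of $UK-UK$ has volume at least $(Cn)^{-k}$. Minkowski's theorem gives a nonzero integer functional of width $O(n)$.

(b) Apply (5) to $C'K$ for a large constant $C'$. This forces $k\le n/2$, and $C'K$ covers $U^\perp$. If $\mu\,UK$ covers $\mathbb R^k$, then $(\mu+C')K$ covers $\mathbb R^n$. The body $UK$ inherits the hypothesis, so induction applies.

(c) The density proportional to $\prod\cos^2(x_i/6)$ on the cube has $J=I/9$. In lattice coordinates, (3) fails for every $U\ne0$. Apply Theorem 5. ∎

For a lattice $\Lambda$ and $\Sigma\succeq0$, let $\theta_\Lambda(\Sigma)=\sum\exp(-x^T\Sigma^{-1}x/2)$, summed over the points of $\Lambda$ in the range of $\Sigma$. Recall that $\Lambda$ has a *canonical filtration*. Its quotients have increasing normalized determinants $\varrho=\det^{1/\mathrm{rank}}$, and every rank-$j$ sublattice of such a quotient has determinant at least $\varrho^j$. The first part of the next lemma also follows from [LRR].

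**Lemma 12.** Let $\Lambda$ have rank $d$.

(a) If all sublattices have determinant at least 1, then $\log\theta_\Lambda(\Sigma)\le\kappa\,\mathrm{tr}\Sigma$ for $\Sigma\succ0$, where $\kappa=18\pi^4$.

(b) If all sublattices have determinant at least $e^{-O(d)}$, then every ball of radius $O(\sqrt d)$ contains $e^{O(d)}$ lattice points.

*Proof.* (a) By Poisson summation, $\theta_\Lambda(\Sigma)=\det(\Lambda^*)\sum_{y\in\Lambda^*}\gamma(y)$, where $\gamma$ is the centered Gaussian density with inverse covariance $4\pi^2\Sigma$. Pairing $y$ with $-y$ gives $\sum\gamma(y+x)\ge e^{-2\pi^2x^T\Sigma x}\sum\gamma(y)$. By Corollary 3(c), $\Lambda^*$ has a fundamental domain inside $[-3\pi,3\pi]^d$, in an eigenbasis of $\Sigma$. Integrate over this domain.

(b) Shifted Gaussian sums are at most centered ones. So it suffices to bound $\theta_\Lambda(I)$, which is at most the product of the corresponding sums over the canonical quotients. By (a) and Poisson summation, a quotient of rank $j$ contributes at most $\max(1,1/\varrho)^je^{\kappa j}$. The product of the factors $\varrho^{-j}$ with $\varrho<1$ is the inverse determinant of a sublattice. ∎

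## 4. Finding flat subspaces

Throughout, randomized subroutines are repeated until their error probability is negligible, and real parameters are replaced by rational approximations.

**Lemma 13.** Given a rank-$d$ lattice $\Lambda$ with a nonzero sublattice of determinant at most 1, one can find a nonzero sublattice of determinant at most $C_1^{\mathrm{rank}}$ in randomized time $2^{O(d)}\mathrm{poly}$.

*Proof.* Let $\Gamma(\Sigma)$ be the covariance of the discrete Gaussian whose weights are the terms of $\theta_\Lambda(\Sigma)$. By Poisson summation this distribution is $\Sigma$-subgaussian, so $\Gamma(\Sigma)\preceq\Sigma$. Squares of linear forms are nonnegatively correlated under it [RS]. Differentiating shows that $\Gamma$ is monotone in the semidefinite order.

We use a variant of a variational problem from [LRR]. The function $\log\theta_\Lambda(\Sigma)-\frac12\mathrm{tr}\Sigma$ is upper semicontinuous and tends to $-\infty$. By Poisson summation it is positive at the orthogonal projector onto the span of the promised sublattice. So it has a maximizer $\Sigma_*\ne0$. Stationarity on the range of $\Sigma_*$ gives $\Gamma(\Sigma_*)=\Sigma_*^2$. In particular $\Sigma_*\preceq I$.

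Put $C_1=16\sqrt\kappa$. If $\det\Lambda\le C_1^d$, return $\Lambda$. Otherwise we find a short nonzero $y\in\Lambda^*$ with $\Sigma_*y=0$ and repeat on $\Lambda\cap y^\perp$. The equation for $\Sigma_*$ remains valid there, so the lattice never becomes zero.

*Computing a matrix above $\Sigma_*$.* Let $\delta=1/(3200d^3)$ and $\mathcal T(\Sigma)=(\Gamma(\Sigma)+\delta\Sigma)^{1/2}$. This map is monotone. Take $2=\beta_0>\beta_1>\dots\ge1$ with sufficiently small inverse-polynomial gaps. Starting from $\Sigma_0=8I$, compute matrices with
$$\beta_{t+1}\mathcal T(\Sigma_t)\preceq\Sigma_{t+1}\preceq\beta_t\mathcal T(\Sigma_t).$$
By induction, the sequence decreases and stays above both $\Sigma_*$ and $\delta I$. Inverse-polynomial accuracy in $\Gamma$ suffices, and discrete Gaussian sampling [ADRS] provides it. Within $O(d\log 2d)$ steps, some step reduces the determinant by a factor of at most 2. The matrix $\Sigma$ before that step satisfies $\mathcal T(\Sigma)\succeq\Sigma/4$.

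*Extracting $y$.* Let $\Pi$ project onto the last canonical quotient, whose normalized determinant is at least $C_1$. Put $S=\Pi\Sigma\Pi$, viewed on the range of $\Pi$. Increasing $\Sigma$ to infinity along $\ker\Pi$ shows that $\Pi\Gamma(\Sigma)\Pi\preceq\Gamma_{\Pi\Lambda}(S)$. By Cauchy–Schwarz, Jensen's inequality and Lemma 12(a),
$$\frac{\mathrm{tr}S}{16}\le\frac{(\mathrm{tr}\,\Pi\mathcal T(\Sigma))^2}{\mathrm{tr}S}\le\mathrm{tr}\big(S^{-1}\Pi\mathcal T(\Sigma)^2\Pi\big)\le4\log\theta_{\Pi\Lambda}(2S)+\delta d\le\frac{\mathrm{tr}S}{32}+\delta d .$$
So $\mathrm{tr}S\le32\delta d$. By Minkowski's theorem, $(\Pi\Lambda)^*\subseteq\Lambda^*$ contains a nonzero vector of squared length at most $d$.

Compute a nonzero $y\in\Lambda^*$ minimizing $y^T\Sigma y$ [MV]. Then $y^T\Sigma y\le32\delta d^2$ and $|y|^2\le32d^2$. Let $s=y^T\Sigma_*y\le1/(100d)$. Under the discrete Gaussian for $\Sigma_*$, the variable $\langle y,X\rangle$ is integer-valued and subgaussian with variance proxy $s$. If $s>0$, then
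$$s^2\le|y|^2|\Sigma_*y|^2=|y|^2\,\mathbb E\langle y,X\rangle^2\le96d^2e^{-1/(2s)},$$
which is false in this range. So $\Sigma_*y=0$. ∎

We also need to handle many quadratic forms at once. We use a subgradient method on chains of subspaces; compare [HH].

**Lemma 14.** Given rational positive definite $d\times d$ matrices $\Sigma_1,\dots,\Sigma_N$, let $\varphi=\frac1N\sum\varphi_{\Sigma_j}$. In randomized time $2^{O(d)}\mathrm{poly}$ one can find a rational $U$ with
$$\varphi(U)\le\min_V\big(\varphi(V)+C_2\dim V\big)+1 .$$

*Proof.* Write $\varphi_j=\varphi_{\Sigma_j}$. Choose a polynomially bounded integer $R\ge1$ with $e^{-2R}I\preceq\Sigma_j\preceq e^{2R}I$. Then $\varphi_j\ge-Rd$. The *slope* of a piece $W'/W$ is $(\varphi_j(W')-\varphi_j(W))/\dim(W'/W)$.

For a single $j$, any piece can be refined into pieces of increasing slopes, such that no subspace of a piece has slope more than $C_2=\log C_1+2$ below the slope of that piece. We do this as in [Da]. While the condition fails, Lemma 13 finds a subspace whose slope is lower by at least 1. Insert it, and keep only the lower convex hull of the points $(\dim,\varphi_j)$. Each insertion lowers the hull by at least 1 at an integer abscissa, so there are polynomially many insertions.

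Let $M=5Rd$. Maintain a chain $\mathbb R^d=U_0\supseteq U_1\supseteq\dots\supseteq U_{M+1}=0$, initially with $U_1=0$. One step is as follows.

1. For each $j$, refine every $U_s/U_{s+1}$ as above. Each resulting piece $i$ has a dimension $d_i$, a level $x_i=s$ and a slope $\sigma_i$.
2. Set $\sigma_i'=0$ if $x_i=0<\sigma_i$, or if $x_i=M$ and $\sigma_i<0$. Otherwise set $\sigma_i'=\sigma_i$.
3. Let $1/(2\eta)$ be the maximum of $R$ and all the $|\sigma_i'|$, over all $j$.
4. Choose $j$ and $\vartheta\in[0,1)$ uniformly. Move each piece for this $j$ to level $\lfloor x_i-\eta\sigma_i'+\vartheta\rfloor$.

The move preserves the order of the pieces, so it defines a new chain.

Let $V$ attain the minimum $\beta$ in the statement. Let $u_i$ be the increase in $\dim(V\cap\cdot)$ across piece $i$. Submodularity gives $\sum\sigma_iu_i\le\varphi_j(V)+C_2\dim V$. Define
$$P=\sum_i\big(u_i(M-x_i)^2+(d_i-u_i)x_i^2\big),\qquad Q=\sum_{s=1}^M\varphi(U_s).$$
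Neither depends on the refinement.

Given $j$, each level changes by $0$ or $\pm1$, with mean $-\eta\sigma_i'$ and mean square $\eta|\sigma_i'|$. Also $\sigma_i'(d_ix_i-Mu_i)\ge\sigma_i(d_ix_i-Mu_i)$. Hence
$$\mathbb E\Delta P\le-2\eta(Q-M\beta)+\eta\,\mathbb E\sum d_i|\sigma_i'| .$$
Next, $Q=\sum x_id_i\bar\sigma_i$, where $\bar\sigma_i$ is the slope for $\varphi$, and $|\bar\sigma_i-\sigma_i|\le2R$. Hence
$$\mathbb E\Delta Q\le-\tfrac\eta2\,\mathbb E\sum d_i\sigma_i'^2+2\eta R^2d .$$
As long as $\varphi(U_s)>\beta+1$ for all $1\le s\le M$, these combine to give
$$\mathbb E\Delta(P+2Q/R)\le-\eta M-\frac{\eta}{2R}\,\mathbb E\sum d_i\sigma_i'^2\le-\frac1{4N}.$$
The quantity $P+2Q/R$ starts at most $M^2d$ and is always at least $-2Md$. So a suitable subspace appears after polynomially many steps in expectation. Return the best one seen.

The maximum of $\varphi$ over the chain grows by $O(Rd)$ per step, so encoding lengths remain polynomial. ∎

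## 5. The potential

### 5.1 Weighted entropy

For a random vector $X$, write $h(V)$ for the entropy of $VX$, and $h(V|W)=h(V)-h(W)$ for $W\subseteq V$. The function $h$ is submodular on rational subspaces. Indeed, replacing a lattice of functionals by a finite-index sublattice only increases entropy.

Fix a convex body $K$ and a chain of rational subspaces from $0$ to $\mathbb R^n$. Choose unimodular coordinates $x=(x_1,\dots,x_m)$, with $x_i\in\mathbb R^{d_i}$, whose initial segments correspond to the chain. Given weights $\omega_i>0$, define
$$\Phi(K;\omega)=\max_{X\in K}\sum_i\omega_i\,h(X_i|X_{<i}).$$
Let $\psi_m$ be $0$ on $K$ and $-\infty$ outside, and put
$$\psi_{i-1}(x_{<i})=\omega_i\log\int e^{\psi_i/\omega_i}\,dx_i .$$
By the Gibbs variational principle, $\Phi=\psi_0$. The maximum is attained by the *Gibbs vector*, whose conditional densities are proportional to $e^{\psi_i/\omega_i}$. Splitting a block into two blocks of the same weight changes nothing.

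The next lemma extends a known concavity property in the temperature (see [FMW]). It shows in particular that these conditional densities are log-concave.

**Lemma 15.** The function $\psi_i-\sum_{j>i}d_j\omega_j\log\omega_j$ is jointly concave in $(x_{\le i},\omega)$. If $h_i$ are the block entropies of the Gibbs vector for $\omega$, then
$$\Phi(K;\omega')\le\Phi(K;\omega)+\sum(\omega_i'-\omega_i)h_i+\sum d_i\Big(\omega_i'\log\frac{\omega_i'}{\omega_i}-\omega_i'+\omega_i\Big).\tag{6}$$

*Proof.* Let $\chi(z,x)$ be concave, with $x\in\mathbb R^d$, and let $a>0$ be one coordinate of $z$. The perspective $b\chi(z/b,x/b)$ is concave. By Prékopa's theorem, so is $G(z,b)=\log\int e^{b\chi(z/b,x/b)}dx$. Taking a perspective again,
$$aG(z/a,1/a)=a\log\int e^{\chi(z,x)/a}dx-da\log a$$
is concave in $z$. The first claim follows by downward induction on $i$.

The concave function $\Phi(K;\omega')-\sum d_i\omega_i'\log\omega_i'$ lies above the smooth function $\sum\omega_i'h_i-\sum d_i\omega_i'\log\omega_i'$ and touches it at $\omega$. So it lies below the tangent plane of the smooth function at $\omega$. This is (6). ∎

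### 5.2 Flags

Given $B\ge100$, fix weights $1=a_0>a_1>\dots>a_r=1/B$ with
$$a_{l+1}\le a_l/2,\qquad\sum_{l<r}a_l\log(1/a_{l+1})=O(1),\qquad r=O(\log^*B).\tag{7}$$
To obtain $1/a_r,\dots,1/a_1$, iterate $b\mapsto(\log b)^2$ from $B$ until the value is at most 100. Put $a_{r+1}=0$, and $b_l=\log(1/a_{l+1})$ for $l<r$.

A *flag* $\mathcal U$ is a chain $0=U_{-1}\subseteq U_0\subseteq\dots\subseteq U_r=\mathbb R^n$ of rational subspaces. Give the block $U_l/U_{l-1}$ weight $a_l$, so that
$$\Phi_{\mathcal U}(K)=\max_{X\in K}\sum_l(a_l-a_{l+1})\,h(U_l).$$

A *section* of $K$ is a set $Z=K\cap\{Vx=y\}$, with $V$ rational and $y$ real, that is full-dimensional in $\{Vx=y\}$. It carries the lattice $\mathbb Z^n\cap V^\perp$ and the flag of restricted functionals. For any nonempty compact convex $K$, define
$$\Psi_{\mathcal U}(K)=\sup_Z\Phi_{\mathcal U}(Z).$$
Points are sections, so $\Psi\ge0$.

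**Lemma 16.** Let $X$ be the Gibbs vector of $(K,\mathcal U)$, and let $U_{l-1}\subseteq W\subseteq U_l$. Let $\Sigma_y$ be the covariance of the block $U_l/W$ given $WX=y$. There are points $y_1,\dots,y_N$ such that, for all rational $W\subseteq V\subseteq U_l$,
$$\Big|\frac1N\sum_j\varphi_{\Sigma_{y_j}}(V/W)-h(V|W)\Big|\le C\dim(V/W).$$
If $K$ is a projection of a given rational polyhedron, matrices with this property can be computed in randomized time $n^{2^{O(r)}}\mathrm{poly}$.

*Proof.* By (2), the estimate holds with the expectation in place of the average. To pass to samples, use a Euclidean structure in which $B_2^n\subseteq K\subseteq2n^2B_2^n$. The conditional densities are proportional to
$$f_r=1_K,\qquad f_{l-1}=\Big(\int f_l\,dx_l\Big)^{a_l/a_{l-1}}.$$
By Brunn's principle, each $f_l^{1/n}$ is concave on its support. So shrinking a conditional support by a factor $1-\eta$, about any of its points, loses probability at most $2n\eta$.

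Consequently, if the current fiber of $K$ contains a ball of radius $\varrho$, then with probability at least $1-2n\eta$ the next fiber contains a ball of radius $\eta\varrho$. The logarithms of the eigenvalues of $\Sigma_y$ therefore have exponential tails at scale $n^{O(1)}$. Truncating them at $\pm n^{O(1)}$ changes the expectation by at most $\dim(V/W)$.

The difference $\varphi_{\Sigma_y}-\varphi_I$ depends only on the real subspace. Hoeffding's inequality on a net of the Grassmannians, of size $\exp(n^{O(1)})$, shows that polynomially many samples suffice. The same holds if each sample has total variation error $n^{-O(1)}$ and each covariance is known only within a factor 2.

It remains to sample. Round a given conditional support within a factor $n^{O(1)}$, using linear programming, and shrink it by $1-\varepsilon/n^{O(1)}$. On the shrunken support, $\log f_l$ is $(n/\varepsilon)^{O(1)}$-Lipschitz. The Metropolis ball walk [LV], annealed from the uniform density, samples and integrates $f_l$ to error $\varepsilon$ with $(n/\varepsilon)^{O(1)}$ evaluations. This number does not depend on the input length.

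Function values enter only through acceptance ratios and empirical averages. So it is enough to evaluate $f_l$ with relative error and failure probability $(\varepsilon/n)^{O(1)}$, which we do recursively. The recursion has depth at most $r+1$. ∎

### 5.3 The branching inequality

Let $\mathcal U^\circ$ be a flag with $U_0^\circ=0$. A flag $\mathcal U$ with $U_l\supseteq U_l^\circ$ for all $l$ is *admissible* if its Gibbs vector has the following properties, where $N_l=U_l^\circ+U_{l-1}$.

- **(A1)** For $l\ge1$ and $U_{l-1}\subseteq V\subseteq U_l$: $\;h(V|U_{l-1})\ge(C_3+\log(1/a_l))\dim(V/U_{l-1})$.
- **(A2)** For $l<r$ and $N_l\subseteq V\subseteq U_l$: $\;h(U_l|V)\le C_4b_l\dim(U_l/N_l)$.

Here $C_3\ge2$ is sufficiently large, and $C_4$ is sufficiently large in terms of $C_3$.

**Proposition 17.** Let $\mathcal U$ be admissible. Put $k=\dim U_0$, $K_y=K\cap\{U_0x=y\}$, and $\Delta=\sum_{l<r}a_lb_l\dim(U_l/U_l^\circ)$.

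(a) If $k=0$, then $K$ contains an integer point.

(b) If $k\ge1$, then for every translate $\Lambda$ of $\mathbb Z^k$,
$$\sum_{y\in\Lambda\cap U_0K}e^{\Psi_{\mathcal U}(K_y)/2}\ \le\ e^{\Psi_{\mathcal U^\circ}(K)/2+C_5\Delta}.$$

*Proof of (a).* Fix $l\ge1$. Take the conditional laws given by Lemma 16 with $W=U_{l-1}$, scale them by $a_l$, and apply Theorem 2. By (A1), the resulting subspace must be zero. A Minkowski average of fibers lies in a single fiber. So there is $y_l$ such that $a_l$ times the fiber of $U_lK$ over $y_l$ covers the $l$-th block.

Fix $p_0\in K$ and consider
$$x=\sum_{l\ge1}a_lp_l+\Big(1-\sum_{l\ge1}a_l\Big)p_0\in K,$$
where $p_l\in K$ and $U_{l-1}p_l=y_l$. Choose $p_1,p_2,\dots$ in order, using $p_l$ to make block $l$ of $x$ integral. Later choices do not affect this block.

*Proof of (b).* The vector $Y=U_0X$ has density $g\propto e^{\psi}$, where $\psi(y)=\Phi_{\mathcal U}(K_y)$. Put $\bar y=\mathbb EY$ and
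$$\mu=\mathbb E\psi(Y)=\sum_{l\ge1}(a_l-a_{l+1})\,h(U_l|U_0).$$

*Step 1: $\mu\le\Psi_{\mathcal U^\circ}(K)+C_4\Delta$.* Using the conditional law of $X$ on each section $K_Y$ gives
$$\Psi_{\mathcal U^\circ}(K)\ge\sum_{l\ge1}(a_l-a_{l+1})\,h(U_l^\circ+U_0\,|\,U_0).$$
For $l<r$ and $U_l^\circ\subseteq V\subseteq U_l$, submodularity gives
$$h(U_l|V)\le h(U_l|V+U_{l-1})+h(U_{l-1}|V\cap U_{l-1}).$$
By (A2) and induction, this is at most $C_4\sum_{i\le l}b_i\dim(U_i/U_i^\circ)$. Take $V=U_l^\circ+U_0$, multiply by $a_l-a_{l+1}$, and sum.

*Step 2: $\Psi_{\mathcal U}(K_y)\le2\psi((y+\bar y)/2)-\mu$.* Let $Z$ be a section of $K_y$, with space of equations $V\supseteq U_0$. By a slight contraction toward an interior point and continuity, we may assume $Z\subset\mathrm{int}K$.

For $l\ge1$, split block $l$ at $V_l=U_{l-1}+(U_l\cap V)$, and let $j_l=\dim(V_l/U_{l-1})$. Define $\omega^-$ and $\omega^+$ by changing the weight of $V_l/U_{l-1}$ to $\varepsilon a_l$ and $(2-\varepsilon)a_l$ respectively. By Lemma 15,
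$$\psi\Big(\frac{y+Y}2\Big)\ge\tfrac12\Phi(K_y;\omega^-)+\tfrac12\Phi(K_Y;\omega^+)-\sum a_lj_l\log2.\tag{8}$$

On $Z$, the coordinates of $V_l/U_{l-1}$ are functions of earlier coordinates. The coordinates of $U_l/V_l$ generate a finite-index sublattice of the $l$-th block of functionals of $Z$. Take the Gibbs vector of $Z$ and add a small independent uniform noise to the coordinates of each $V_l/U_{l-1}$. This shows that $\liminf_{\varepsilon\to0}\Phi(K_y;\omega^-)\ge\Phi_{\mathcal U}(Z)$.

Using the conditional law of $X$ and (A1),
$$\mathbb E\,\Phi(K_Y;\omega^+)\ge\mu+(1-\varepsilon)\sum a_lh(V_l|U_{l-1})\ge\mu+2(1-\varepsilon)\sum a_lj_l .$$
Take expectations in (8), use the concavity of $\psi$, and let $\varepsilon\to0$.

*Step 3: summation.* We have $\psi-\mu=\log g+h(Y)$. So Step 2 and (2) give
$$e^{\Psi_{\mathcal U}(K_y)/2}\le e^{\mu/2+k}\,g(z)/\max g,\qquad z=(y+\bar y)/2 .$$
The points $z$ lie in a translate of $\frac12\mathbb Z^k$.

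Use the Euclidean structure $\Sigma^{-1}$, where $\Sigma=\mathrm{Cov}\,Y$. The sublattice $\mathbb Z^k\cap V^\perp$ has log-determinant $\varphi_\Sigma(V)-\varphi_\Sigma(\mathbb R^k)$. This is at least $-O(k)$, by (2) and (A2) with $l=0$. So Lemma 12(b) applies.

The ball $\mathcal B$ of radius $\sqrt{2k}$ about $\bar y$ has probability at least $1/2$. Hence $\int_{\mathcal B}\sqrt g\ge1/(2\sqrt{\max g})$. By log-concavity,
$$\sum_z\sqrt{g(z)}\int_{\mathcal B}\sqrt g\ \le\ \sum_z\int_{\mathcal B}g\Big(\frac{z+x}2\Big)dx=2^k\int g(w)\,\#\{z:2w-z\in\mathcal B\}\,dw\le e^{O(k)}.$$
Thus $\sum_zg(z)/\max g\le e^{O(k)}$. Since $k=O(\Delta)$, Step 1 completes the proof. ∎

### 5.4 Finding an admissible flag

Start from $\mathcal U=\mathcal U^\circ$. For a large constant $\tau$, put $\tau_l=\tau+3b_l$ and
$$\mathcal E(\mathcal U)=\Phi_{\mathcal U}(K)-\sum_{l<r}(a_l-a_{l+1})\tau_l\dim U_l .$$
Lemma 16 provides an estimate $\hat h$ with $h(V|W)\le\hat h(V)\le h(V|W)+2C\dim(V/W)$. After rescaling the matrices, Lemma 14 approximately minimizes $\hat h(V)-\sigma\dim(V/W)$ for any chosen $\sigma$. For each $l<r$ we try two moves.

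**Enlarge $U_l$.** Search $U_l\subseteq V\subseteq U_{l+1}$, with $W=U_l$ and $\sigma=\tau_l-2b_l-1$. If the value found is negative, replace $U_l$ by $V$. With $j=\dim(V/U_l)$, (6) shows that $\mathcal E$ changes by at most
$$(a_l-a_{l+1})(\sigma-\tau_l)j+a_lb_lj\le-a_r .$$
If the move fails, Lemma 14 gives $h(V|U_l)\ge(\tau+b_l-O(1))\dim(V/U_l)$ for all $V$ in the range. This is (A1) at level $l+1$.

**Shrink $U_l$.** Suppose $d=\dim(U_l/N_l)>0$. Search $N_l\subseteq V\subseteq U_l$, with $W=N_l$ and $\sigma=\tau_l$. If the value found is at least $(2C+2)d$ below the value at $U_l$, replace $U_l$ by $V$. With $j=\dim(U_l/V)$, we then have $h(U_l|V)\ge\tau_lj+2d$. By (6), $\mathcal E$ changes by at most
$$(a_l-a_{l+1})(j-2d)\le-a_r .$$
If the move fails, Lemma 14 gives $h(U_l|V)\le(\tau_l+O(1))d$ for all $V$ in the range. This is (A2).

So every move lowers $\mathcal E$ by at least $a_r$, and a flag at which all moves fail is admissible.

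## 6. Proof of Theorem 1

By standard bounds, we may restrict $x$ to a box contained in a ball of radius $R$, with $\log R=L^{O(1)}$. Let $K$ be the projection of the feasible region onto $x$. It suffices to decide whether $K$ contains an integer point, since binary search on the coordinates then finds one. Take $B=\max(100,\log2R)$ in (7).

A node of the search consists of an affine lattice subspace that meets $K$, the intersection (again called $K$), and a flag $\mathcal U^\circ$ with $U_0^\circ=0$. At the root, $U_l^\circ=0$ for all $l<r$. At each node, do the following.

1. If the subspace is a point, answer yes.
2. Compute a rounding ellipsoid of $K$. If it is degenerate or has an axis shorter than $\varrho=(2^nR)^{-Cn}$, find a lattice direction of width less than 1. Recurse on the at most one nonempty lattice slice, with the restricted flag.
3. Otherwise compute an admissible flag $\mathcal U$. If $U_0=0$, answer yes.
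4. If $U_0\ne0$, recurse on $K_y$ for every integer point $y\in U_0K$, with the restriction of $\mathcal U$.

If no node answers yes, answer no. Correctness follows from Proposition 17(a).

In step 2, lengths are measured in the original metric. Enlarge all short axes to $\varrho$ and apply LLL reduction. The current lattice has determinant at least 1, so this gives a suitable dual vector, of length at most $1/\varrho$.

**Size of the tree.** Give a node the weight
$$\exp\Big(\tfrac12\Psi_{\mathcal U^\circ}(K)+C_5\sum_{l<r}a_lb_l\,\mathrm{codim}\,U_l^\circ\Big)\ \ge\ 1 .$$
At the root, $\Psi\le a_rn\log2R\le n$. By (7), the root has weight $2^{O(n)}$.

The weights of the children of a node sum to at most its own weight. In step 4 this is Proposition 17(b). In step 2 neither $\Psi$ nor any codimension increases. The depth is at most $n$, so there are $2^{O(n)}$ nodes.

**Enumeration.** By Proposition 17(b), every translate of $U_0K$ contains at most $2^{O(n)}$ integer points. The algorithm of [DPV] lists the lattice points of a $k$-dimensional convex body in time $2^{O(k)}\mathrm{poly}$ times the largest number of lattice points in a translate. So step 4 takes time $2^{O(n)}\mathrm{poly}$.

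**Encoding lengths.** The same bound gives $\mathrm{vol}(U_0K)\le2^{O(n)}$. Since $K$ contains a ball of radius $\varrho$, step 4 multiplies the determinant of the current lattice by at most $(2n/\varrho)^{O(n)}$. Step 2 multiplies it by at most $1/\varrho$. So the affine lattices at all nodes have descriptions of length $L^{O(1)}$, with a single polynomial for the whole tree.

Work in these lattice coordinates. Testing $\Phi$ on the uniform distribution in an inscribed ball gives
$$\mathcal E(\mathcal U)\ge\sum_l(a_l-a_{l+1})\varphi_I(U_l)-L^{O(1)},\qquad\text{where }\varphi_I\ge0 .$$
Initially $\mathcal E\le\Psi_{\mathcal U^\circ}(K)=O(n)$, and $1/a_r=L^{O(1)}$. So the search in Section 5.4 makes $L^{O(1)}$ moves, and every flag it visits has encoding length $L^{O(1)}$.

**Time per move.** Lemma 14 costs $2^{O(n)}L^{O(1)}$. Lemma 16 costs $n^{2^{O(r)}}L^{O(1)}$. Since $r=O(\log^*L)$,
$$n^{2^{O(r)}}\le\exp\big(\log^2n+2^{O(r)}\big)\le2^{O(n)}L^{O(1)}.$$

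Finally, amplify the subroutines so that all calls succeed with probability at least $2/3$, and abort if the time bound is exceeded. ∎
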